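\documentclass{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\usepackage{enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\gen}{\mathcal{L}}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{proposition}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[teo]{Remark}
\newtheorem{example}[teo]{Example}
\newtheorem{cond}[teo]{Condition}

\begin{document}
\title{Uniqueness in the inverse potential problem for star-shaped domains with different centers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given two bounded domains of $\R^N$, each star-shaped with respect to a point of its own,
we prove that they are equal, up to a null set, if their Newtonian potentials agree near infinity.
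This removes the common center from Novikov's theorem of 1938.
One of the domains must be free of sharp corners (a $C^1$ boundary suffices),
and the other needs only a boundary of measure zero.
Each domain is placed in the negative set of an optimal stopping problem and enlarged to the corresponding continuation region.
After a large enlargement the two regions merge, and we show that they cannot separate when the enlargement is undone.
Extensions to discounted potentials, to spirallike domains and to arbitrary star-shaped polygons are given.
\end{abstract}

\section{Introduction}

Given a bounded open set $\Omega\subset\R^N$, $N\geq2$, and the Newtonian kernel $G$ (logarithmic when $N=2$),
consider the \emph{potential}
\[
U^\Omega(x)=\int_\Omega G(x-y)\,dy .
\]
The \emph{exterior inverse problem} asks to recover $\Omega$ from the values of $U^\Omega$ near infinity or,
equivalently, from the integrals over $\Omega$ of the harmonic polynomials.
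Its uniqueness part is the question whether
\begin{equation}\label{eq:equal}
U^{\Omega_1}=U^{\Omega_2}\quad\text{outside some ball}
\end{equation}
forces $\Omega_1$ and $\Omega_2$ to coincide.
Some geometric hypothesis is necessary.
A ball and a concentric shell of the same volume satisfy \eqref{eq:equal},
and so do certain pairs of Jordan domains \citep{Sakai1978} and of simple polygons \citep{StrakhovBrodsky1986}.

The basic positive result is due to \citet{Novikov1938}:
uniqueness holds when the two domains are star-shaped \emph{with respect to a common point}.
For the theory that grew out of it see \citet{Prilepko1966}, \citet{Zalcman1987} and \citet{Isakov1990}.
A second group of results uses convexity, and assumes that the potentials agree on the whole complement of the union.
\citet{Shahgholian1992} proves uniqueness when the intersection is convex,
and \citet{GardinerSjodin2008} when one domain is convex and the other is solid.
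In the later account of \citet[Theorem 1.1]{AmeurEtAl2020},
the star-shaped case still carries the hypothesis of a common center.

This hypothesis is a real restriction.
The potential gives the center of mass of the domain, but a star-shaped domain need not be star-shaped about that point,
and need not even contain it.
So Novikov's theorem applies only when a center is known in advance.
Its proof integrates over both domains along the same family of rays, which cannot be done with two centers.
As far as we know, it has remained open whether the centers may differ, even for smooth domains in the plane.
We prove that they may, in every dimension, provided one of the two domains has no sharp corners.

Our method shares the idea of enlargement with that of \citet{CrocceMordecki2019} for the optimal stopping of one-dimensional diffusions.
They write the value function as a Green potential of a signed measure $\sigma$,
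enlarge the negative set of $\sigma$ until it is balanced, and merge the enlargements that meet.
We enlarge the two domains at once, in the following steps:
\begin{enumerate}
\item[(1)] Attach to each domain a signed density that is negative on the domain and on a tube of radius $t$ around the segment joining the two centers.
\item[(2)] Enlarge each negative set to its continuation region. The tube is star-shaped about both centers, so each region stays star-shaped about its own center.
\item[(3)] Deduce from \eqref{eq:equal} that the two regions merge when $t$ is large.
\item[(4)] Show that, as $t$ decreases, they can separate only if one of them acquires a puncture or its boundary touches one of the original domains.
\item[(5)] Exclude both possibilities, and let $t$ go to zero.
\end{enumerate}

In several variables the enlargement is known as partial balayage \citep{Sakai1982,GustafssonSakai1994}.
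It was applied to the inverse problem by \citet{Sakai1982}, \citet{Gustafsson1990} and \citet{GardinerSjodin2008},
and Lemma \ref{lem:merge}(a) is the usual minimality argument of that theory.
Families of enlargements are weak Hele-Shaw flows, whose relation with the inverse problem is described in \citet{VarchenkoEtingof1992}.
That injection at the center preserves star-shapedness goes back to \citet{DiBenedettoFriedman1984},
and the role of the right angle for corners is known from \citet{KingEtAl1995}.
Lemma \ref{lem:cover} adapts the non-degeneracy argument in \citet{Caffarelli1998}.
Our contribution is the source spread along the segment, together with the backward argument in steps (4) and (5).

Section \ref{section:main} contains the definitions and the main result.
Section \ref{section:generalizations} extends it in two directions, and section \ref{section:examples} gives three examples.
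The proofs are completed in section \ref{section:proof}.

\section{Main result}\label{section:main}

We write $|E|$ for Lebesgue measure and $B_r(x)$ for open balls, and we normalize $G$ by $-\Delta G=\delta_0$.
A set $E$ is \emph{star-shaped} with respect to $p\in E$ if it contains the segment from $p$ to each of its points.
The rays from $p$ are not required to cross the boundary transversally.
Sharp corners are excluded by the following condition.

\begin{cond}\label{cond:blunt}
A boundary point $x_0$ of an open set $\Omega$ is \emph{blunt} if there are a unit vector $e$ and $r_0>0$ such that
\[
x_0+\Gamma\subset\Omega,\qquad\text{where}\quad
\Gamma=\left\{y\in\R^N\colon |y|<r_0,\ y\cdot e>|y|/\sqrt N\right\}.
\]
The set $\Omega$ is \emph{blunt} if all its boundary points are blunt.
\end{cond}

Every domain of class $C^1$ is blunt.
In the plane $\Gamma$ is a right-angled sector, so polygons without acute interior angles are blunt too.

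\begin{teo}\label{theorem:main}
Let $\Omega_1,\Omega_2\subset\R^N$, $N\geq2$, be bounded open sets,
star-shaped with respect to points $p_1\in\Omega_1$ and $p_2\in\Omega_2$ respectively.
Assume that $\Omega_1$ is blunt and that $|\partial\Omega_2|=0$.
If \eqref{eq:equal} holds, then $|\Omega_1\,\triangle\,\Omega_2|=0$.
\end{teo}

\begin{remark}
Open sets that differ by a null set have the same closure.
Hence $\Omega_1=\Omega_2$ when each set is the interior of its closure, as happens for $C^1$ domains.
The theorem assumes nothing about the position of $p_1$ and $p_2$,
nor about the potentials in the bounded components of the complement of $\Omega_1\cup\Omega_2$.
It does not cover pairs in which neither domain is blunt.
We settle that case for planar polygons in Theorem \ref{teo:polygons}, and leave it open in general.
\end{remark}

We now describe the enlargement.
Call a bounded measurable function $\sigma$ on $\R^N$ \emph{admissible} if, outside some ball, it is bounded below by a positive constant.
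To each admissible $\sigma$ corresponds a unique compactly supported solution $u$ of the obstacle problem
\begin{equation}\label{eq:obstacle0}
u\geq0,\qquad \Delta u\leq\sigma,\qquad \Delta u=\sigma\ind{C},\quad\text{where } C=\{u>0\}
\end{equation}
(see Proposition \ref{prop:obstacle}).
This is the value function for the optimal stopping of the Brownian motion generated by $\Delta$, with running cost $\sigma$,
and $C$ is the \emph{continuation region}.
Only the analytic formulation will be used.
As $u$ has compact support, it has the representation
\[
u(x)=-\int_C G(x-y)\,\sigma(y)\,dy .
\]
So the potential of $\sigma\ind{C}$ is zero outside $C$ and negative inside.
These are the $N$-dimensional counterparts of the balance conditions in Theorem 2.1 of \citet{CrocceMordecki2019}.

For $t\geq0$ and $j=1,2$ define
\begin{equation}\label{eq:sigma}
\sigma_j^t=\frac1{1+t}-\ind{\Omega_j}-(1+t)\ind{K_t},
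\qquad K_t=\{x\colon\dist(x,[p_1,p_2])<t\},
\end{equation}
and let $u_j^t$ and $C_j^t$ be the corresponding solution and continuation region.
For $t>0$ the negative set of $\sigma_j^t$ is $\Omega_j\cup K_t$.
Put
\[
v=U^{\Omega_1}-U^{\Omega_2},
\]
which has compact support by \eqref{eq:equal}.
We say that the two problems are \emph{merged} at $t$ if $t$ belongs to
\begin{equation}\label{eq:M}
M=\{t\geq0\colon u_1^t-u_2^t=v\}.
\end{equation}
Since $u_1^0=u_2^0=0$, the theorem amounts to $0\in M$.

\section{Generalizations}\label{section:generalizations}

\subsection{Discounting and spirals}

The proof uses the rays from $p_j$ only through the similarities that they generate, and it allows a discount rate.
For $\alpha\geq0$ put $\gen=\Delta-\alpha$.
When $\alpha>0$, let $U^\Omega_\alpha$ be the convolution of $\ind{\Omega}$ with the decaying fundamental solution of $\alpha-\Delta$,
and let $U_0^\Omega=U^\Omega$.
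Given points $p_j$ and antisymmetric matrices $R_j$, consider the flows
\[
\Phi_j^s(x)=p_j+e^{s(I+R_j)}(x-p_j),\qquad s\in\R,\quad j=1,2 .
\]
A set $E$ is \emph{$j$-starlike} if $p_j\in E$ and $\Phi_j^{-s}(E)\subset E$ for all $s\geq0$.
When $R_j=0$ this means star-shaped with respect to $p_j$.

\begin{teo}\label{teo:general}
Let $\alpha\geq0$ and assume that $R_j(p_1-p_2)=0$ for $j=1,2$.
Let $\Omega_j$ be a bounded open $j$-starlike set for $j=1,2$, with $\Omega_1$ blunt and $|\partial\Omega_2|=0$.
If $U_\alpha^{\Omega_1}=U_\alpha^{\Omega_2}$ outside some ball, then $|\Omega_1\,\triangle\,\Omega_2|=0$.
\end{teo}

In the plane this includes two domains that are spirallike about the same point with different pitches.
In $\R^3$ the domains may have different centers and be twisted, at different rates, around the line through them.
Section \ref{section:proof} is written in this generality.

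\subsection{Polygons}

By a \emph{polygon} we mean a bounded planar Jordan domain whose boundary consists of finitely many segments.
For polygons no restriction on the angles is needed.

\begin{teo}\label{teo:polygons}
If two star-shaped polygons satisfy \eqref{eq:equal}, then they are equal.
\end{teo}

\begin{proof}
Suppose that near a vertex $y$ a polygon $P$ is the sector of opening $\beta$ whose bisector has direction $e^{i\omega}$.
Put $c_P(y)=e^{-2i\omega}\sin\beta$, and put $c_P=0$ at points that are not vertices.
For a complex polynomial $g$, Green's formula and an integration by parts give
\[
\int_Pg''(z)\,dA(z)=-\frac1{2i}\oint_{\partial P}g'(z)\,d\bar z=\sum_y c_P(y)\,g(y),
\]
because $d\bar z=e^{-2i\theta}dz$ on an edge of direction $e^{i\theta}$ \citep[cf.][]{Davis1964}.
By \eqref{eq:equal} the left-hand side is the same for $\Omega_1$ and $\Omega_2$.
Hence $c_{\Omega_1}=c_{\Omega_2}$ at every point.

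Let $t\in M$, $t>0$, and let $C$ be the common continuation region given by Lemma \ref{lem:common}.
By Lemma \ref{lem:persistence}, it suffices to show that $\Omega_1$ and $\Omega_2$ coincide near every point $y\notin C$.
This is clear if $y\notin\ov{\Omega}_1\cup\ov{\Omega}_2$.
Otherwise, by Lemma \ref{lem:enlargement}(a) and (c), $y$ is an acute vertex of each polygon whose closure contains it.
Then $c_{\Omega_1}(y)=c_{\Omega_2}(y)\neq0$, so $y$ is an acute vertex of both.
The two sectors at $y$ have the same opening, and their bisectors are equal or opposite.

Assume that they are opposite.
The segment $[p_1,y]$ lies in $\ov{\Omega}_1$, so for small $s>0$ the point $y+s(y-p_1)$ lies in $\ov{\Omega}_2$ and is not a vertex of $\Omega_2$.
It therefore belongs to $C$.
As $C$ is star-shaped with respect to $p_1$, we get $y\in C$, a contradiction.
So the two sectors are equal.
\end{proof}

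\section{Examples}\label{section:examples}

\begin{example}[A domain that misses its center of mass]
The domain
\[
\Omega=\bigl((0,3)\times(0,1)\bigr)\cup\bigl((0,1)\times(0,3)\bigr)
\]
is blunt and is star-shaped with respect to $(1/2,1/2)$.
Its center of mass is $(11/10,11/10)$, which lies outside $\ov\Omega$.
By Theorem \ref{theorem:main}, the potential near infinity determines $\Omega$, up to a null set,
among all bounded star-shaped open sets with boundary of measure zero.
\end{example}

\begin{example}[Quadrature domains]
Let $\varphi$ be univalent in the unit disc $\mathbb D$ and holomorphic in a neighborhood of $\ov{\mathbb D}$.
Near any $\zeta\in\partial\mathbb D$ we can write $\varphi=\varphi(\zeta)+\psi^k$, with $\psi$ conformal, $\psi(\zeta)=0$ and $k\geq1$.
It follows that $\varphi(\mathbb D)$ contains a truncated right-angled sector with vertex $\varphi(\zeta)$.
So $\varphi(\mathbb D)$ is blunt, even if it has cusps, and its boundary has measure zero.

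The bounded simply connected quadrature domains of finite order are of this form, with $\varphi$ rational \citep[see][]{AmeurEtAl2020}.
Two domains with the same quadrature identity have the same moments $\int z^k\,dA$, $k\geq0$, and so they satisfy \eqref{eq:equal}.
Thus \emph{a quadrature identity of finite order has at most one bounded star-shaped solution}, up to null sets.
Likewise, the moment map of \citet{KuznetsovaTkachev2003} is injective on the polynomials that are univalent in $\ov{\mathbb D}$,
satisfy $\varphi(0)=0$ and $\varphi'(0)>0$, and map $\mathbb D$ onto a domain that is star-shaped about some point, not necessarily the origin.
\end{example}

\begin{example}[A ball and a shell]
This example shows where the argument stops when a domain is not star-shaped.
Take $\Omega_1=B_1(0)$, $\Omega_2=\{1<|x|<2^{1/N}\}$ and $p_1=p_2=0$ in \eqref{eq:sigma}.
Lemma \ref{lem:merge} still applies, and $0\notin M$, so there is a smallest $t^*>0$ with $[t^*,\infty)\subset M$.
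At $t^*$ the region $C_1$ is a ball, equal to $C_2$ up to a null set, and it contains $\ov\Omega_2$ and hence $\supp v$.
Since $t^*$ is not an interior point of $M$, Lemma \ref{lem:merge}(d) forces $u_2$ to vanish on a sphere inside the cavity of the shell.
This sphere is the kind of puncture that Lemma \ref{lem:puncture} excludes for star-shaped domains.
\end{example}

\section{Proof of the main result}\label{section:proof}

We prove Theorem \ref{teo:general}; Theorem \ref{theorem:main} is the case $\alpha=0$, $R_1=R_2=0$.
Throughout, $\Omega_j$ is bounded, open and $j$-starlike, and $v=U_\alpha^{\Omega_1}-U_\alpha^{\Omega_2}$ has compact support.
The hypotheses on the boundaries are not used before Lemma \ref{lem:cover}.
The functions $u_j^t$ are now defined with $\gen$ in place of $\Delta$, and $M$ is again given by \eqref{eq:M}.
We have $v\in W^{2,p}(\R^N)$ for all finite $p>1$, and
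\begin{equation}\label{eq:difference}
\gen v=\ind{\Omega_2}-\ind{\Omega_1}=\sigma_1^t-\sigma_2^t\qquad\text{for all }t\geq0 .
\end{equation}

We use the following standard facts about a continuous function $z$, with $\gen z$ taken in the sense of distributions.
If $\gen z\geq0$ in a bounded open set and $z\leq0$ on its boundary, then $z\leq0$ in the set (weak maximum principle).
If $z\geq0$ and $\gen z\leq0$ in a connected open set, then $z>0$ or $z\equiv0$ there (strong maximum principle).
If $\gen z=0$ in an open set, then $z$ is real-analytic there.

A $j$-starlike set $E$ is connected, and its closure is $j$-starlike.
If $x\notin E$, then the orbit
\[
\gamma_j(x)=\{\Phi_j^s(x)\colon s\geq0\}
\]
misses $E$ and goes to infinity.
For $s\geq0$ the map $\Phi_j^{-s}$ is a contraction, and it sends $[p_1,p_2]$ into itself because $R_j(p_1-p_2)=0$.
Hence, for $t>0$, the tube $K_t$ is both $1$-starlike and $2$-starlike.

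\begin{proposition}[Obstacle problem]\label{prop:obstacle}
Let $\sigma$ be admissible.
There is a unique compactly supported function $u$, belonging to $W^{2,p}(\R^N)$ for all finite $p>1$, such that
\begin{equation}\label{eq:obstacle}
u\geq0,\qquad \gen u\leq\sigma,\qquad \gen u=\sigma\ind{\{u>0\}}\quad\text{a.e.}
\end{equation}
In particular $u\in C^1$. Moreover:
\begin{enumerate}[\rm(a)]
\item if $w$ is continuous, $w\geq0$ and $\gen w\leq\sigma$, then $u\leq w$;
\item the maps $t\mapsto u_j^t$ are continuous from $[0,\infty)$ to the supremum norm, and $u_j^0=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Given a solution $u$, the set $\{u>w\}$ in (a) is bounded, open and contained in $\{u>0\}$.
On it $\gen(u-w)\geq0$, so it is empty by the weak maximum principle.
This proves (a) and uniqueness.

For existence, choose $m,L,\rho>0$ such that $\sigma\geq-L$ everywhere and $\sigma\geq m$ outside $B_\rho(0)$.
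Define $\rho'$ by $m\rho'^N=(L+m)\rho^N$.
The radial function $w$ that vanishes outside $B_{\rho'}(0)$ and satisfies
\[
\Delta w=m\ind{B_{\rho'}(0)}-(L+m)\ind{B_\rho(0)}
\]
is nonincreasing in $|x|$. Thus $w\geq0$ and $\gen w\leq\Delta w\leq\sigma$.
In a ball $B\supset\ov{B_{\rho'}(0)}$, the obstacle problem with zero boundary values has a solution $u$
that lies in $W^{2,p}(B)$ for all finite $p>1$ and satisfies $u\geq0$, $\gen u\leq\sigma$ and $u(\sigma-\gen u)=0$ a.e.\
\citep[Chapter 1]{Friedman1982}.
As above, $u\leq w$, so $u$ vanishes near $\partial B$ and can be extended by zero.
Since $D^2u=0$ a.e.\ on $\{u=0\}$, we obtain \eqref{eq:obstacle}.

For $t$ in a bounded interval the constants $m,L,\rho$ can be chosen independently of $t$,
so all the $u_j^t$ are supported in one ball $B$.
Given $t,t'$ in this interval, let $\eta\geq0$ solve $-\Delta\eta=|\sigma_j^t-\sigma_j^{t'}|$ in $B$ with zero boundary values.
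The function $z=u_j^t-u_j^{t'}-\eta$ satisfies $\gen z\geq0$ on $\{z>0\}\subset\{u_j^t>0\}$, so $z\leq0$.
By symmetry,
\[
|u_j^t-u_j^{t'}|\leq\eta\leq c_B\,\|\sigma_j^t-\sigma_j^{t'}\|_{L^N(B)},
\]
and the right-hand side tends to zero as $t'\to t$.
Finally $K_0=\emptyset$, so $\sigma_j^0\geq0$, and (a) with $w=0$ gives $u_j^0=0$.
\end{proof}

\subsection{Enlargement}

In this subsection we fix $j$ and $t>0$, and drop them from $u,\sigma,C,\Phi,p,R$. We put
\[
X(x)=(I+R)(x-p),\qquad W=2u-X\cdot\nabla u .
\]

\begin{lemma}[Enlargement]\label{lem:enlargement}\leavevmode
\begin{enumerate}[\rm(a)]
\item $\Omega_j\cup K_t\subset C$.
\item The set $C$ is $j$-starlike, and $W\geq0$.
\item Every blunt boundary point of $\Omega_j$ belongs to $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) On the open set $\Omega_j\cup K_t$ we have $\gen u\leq\sigma\leq-t/(1+t)<0$.
So $u$ does not vanish identically on any component, and $u>0$ there by the strong maximum principle.

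(b) Let $s\geq0$. As $\Omega_j$ and $K_t$ are both $j$-starlike,
\begin{equation}\label{eq:monotone}
\sigma\circ\Phi^{-s}\leq\sigma .
\end{equation}
Put $w=e^{2s}\,u\circ\Phi^{-s}$. Since $\Phi^{-s}$ is a similarity of ratio $e^{-s}$,
\[
\Delta w=(\Delta u)\circ\Phi^{-s}\leq\sigma\circ\Phi^{-s}+\alpha e^{-2s}w\leq\sigma+\alpha w .
\]
Proposition \ref{prop:obstacle}(a) gives $u\leq e^{2s}\,u\circ\Phi^{-s}$.
Hence $\Phi^{-s}(C)\subset C$, and differentiating at $s=0$ we get $W\geq0$.

(c) Let $x_0$ be blunt and suppose that $u(x_0)=0$.
Since $u\geq0$ and $\Delta u$ is bounded, Harnack's inequality gives
\begin{equation}\label{eq:quadratic}
\sup_{B_r(x_0)}u\leq c\,r^2\qquad\text{for all }r>0 .
\end{equation}
Let $\Gamma$ be the cone in Condition \ref{cond:blunt}.
The polynomial $h(y)=N(y\cdot e)^2-|y|^2$ is harmonic, and $0<h\leq(N-1)|y|^2$ in $\Gamma$.
The function $w(y)=h(y)\log(r_0/|y|)$ is continuous on $\ov\Gamma$, vanishes on $\partial\Gamma$, and satisfies
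\[
\Delta w=-(N+2)\frac{h(y)}{|y|^2}\geq-(N+2)(N-1)\quad\text{in }\Gamma .
\]
So $\gen w$ is bounded below in $\Gamma$, while $\gen u\leq-t/(1+t)$ in $x_0+\Gamma$.
By the weak maximum principle, $u(x_0+y)\geq\varepsilon w(y)$ in $\Gamma$ for some $\varepsilon>0$.
For $0<r<r_0$ this gives $u(x_0+re)\geq\varepsilon(N-1)r^2\log(r_0/r)$, which contradicts \eqref{eq:quadratic} for small $r$.
\end{proof}

\begin{lemma}[No punctures]\label{lem:puncture}
Let $O$ be a connected open set with $p\in O$ and $|O\setminus C|=0$. Then $O\subset C$.
\end{lemma}

\begin{proof}
By \eqref{eq:obstacle}, $\Delta u=\sigma+\alpha u$ a.e.\ in $O$, and hence in the sense of distributions in $O$.
As $R$ is antisymmetric, $\Delta(X\cdot\nabla u)=X\cdot\nabla\Delta u+2\Delta u$.
Therefore $\Delta W=-X\cdot\nabla(\sigma+\alpha u)$ in $O$, that is,
\[
\gen W=-X\cdot\nabla\sigma-2\alpha u\quad\text{in }O .
\]
Differentiating \eqref{eq:monotone} at $s=0$ shows that $X\cdot\nabla\sigma$ is a nonnegative distribution.
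Thus $\gen W\leq0$ in $O$.
The function $W$ is continuous and nonnegative, and $W(p)=2u(p)>0$.
By the strong maximum principle, $W>0$ in $O$.
At a zero of the nonnegative function $u$ we have $\nabla u=0$, and so $W=0$.
Hence $u$ has no zeros in $O$.
\end{proof}

\subsection{Merge}

\begin{lemma}[Merge]\label{lem:merge}\leavevmode
\begin{enumerate}[\rm(a)]
\item $t\in M$ if and only if $u_1^t\geq v$ and $u_2^t\geq-v$.
\item The set $M$ is closed and contains all sufficiently large $t$.
\item If $t\in M$ and $t>0$, then $|C_1^t\,\triangle\,C_2^t|=0$.
\item If $t\in M$, $t>0$ and $\supp v\subset C_1^t\cap C_2^t$, then $t$ is an interior point of $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The two inequalities are necessary because $u_j^t\geq0$.
Conversely, if $u_1^t\geq v$, then $w=u_1^t-v$ is nonnegative, and $\gen w\leq\sigma_2^t$ by \eqref{eq:difference}.
Proposition \ref{prop:obstacle}(a) gives $u_2^t\leq u_1^t-v$.
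In the same way $u_2^t\geq-v$ gives $u_1^t\leq u_2^t+v$.

(b) The set $M$ is closed by Proposition \ref{prop:obstacle}(b).
Fix an open ball $B\supset\supp v$, and let $T$ solve $\gen T=-1$ in $B$ with zero boundary values.
Then $T$ has a positive lower bound on $\supp v$.
For large $t$ we have $B\subset K_t$, so $\gen u_j^t\leq\sigma_j^t\leq-t$ in $B$, and hence $u_j^t\geq tT$ in $B$.
Thus $u_j^t\geq|v|$ everywhere when $t$ is large, and (a) applies.

(c) Applying $\gen$ to $u_1^t-u_2^t=v$ and using \eqref{eq:obstacle} and \eqref{eq:difference}, we obtain
\[
\sigma_1^t\,\ind{\R^N\setminus C_1^t}=\sigma_2^t\,\ind{\R^N\setminus C_2^t}\quad\text{a.e.}
\]
By Lemma \ref{lem:enlargement}(a), $\sigma_j^t=1/(1+t)$ outside $C_j^t$. The claim follows.

(d) On the compact set $\supp v$ we have $u_1^t-v=u_2^t>0$ and $u_2^t+v=u_1^t>0$.
By Proposition \ref{prop:obstacle}(b), the inequalities $u_1^{t'}>v$ and $u_2^{t'}>-v$ hold on $\supp v$ for all $t'$ near $t$.
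Outside $\supp v$ the inequalities in (a) are trivial.
\end{proof}

\begin{lemma}[Common region]\label{lem:common}
If $t\in M$ and $t>0$, then $C_1^t=C_2^t$.
This set, denoted $C^t$, is both $1$-starlike and $2$-starlike.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:enlargement}, the open set $C_1^t$ is connected and contains $K_t$, hence $p_2$.
By Lemma \ref{lem:merge}(c), $|C_1^t\setminus C_2^t|=0$.
Lemma \ref{lem:puncture} with $j=2$ and $O=C_1^t$ gives $C_1^t\subset C_2^t$.
The other inclusion is symmetric, and the last assertion is Lemma \ref{lem:enlargement}(b).
\end{proof}

\begin{lemma}[Persistence]\label{lem:persistence}
Assume that, for every $t\in M$ with $t>0$, the equality $\ind{\Omega_1}=\ind{\Omega_2}$ holds a.e.\ in some open set containing $\R^N\setminus C^t$.
Then $|\Omega_1\,\triangle\,\Omega_2|=0$.
\end{lemma}

\begin{proof}
Let $t\in M$, $t>0$, and let $O$ be the open set in the hypothesis.
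By \eqref{eq:difference}, $v$ is real-analytic in $O$.
If $x\notin C^t$, the orbit $\gamma_1(x)$ misses $C^t$, so it joins $x$ to infinity inside $O$.
As $v$ has compact support, it vanishes on the component of $O$ that contains $x$.
Hence $\supp v\subset C^t$, and $t$ is an interior point of $M$ by Lemma \ref{lem:merge}(d).

So $M\cap(0,\infty)$ is open.
By Lemma \ref{lem:merge}(b) it is also nonempty and closed in $(0,\infty)$, and therefore it is all of $(0,\infty)$.
As $M$ is closed, $0\in M$, that is, $v=u_1^0-u_2^0=0$.
Now \eqref{eq:difference} gives the result.
\end{proof}

The last lemma explains why only one of the two domains has to be blunt.

\begin{lemma}[Covering]\label{lem:cover}
Let $t\in M$, $t>0$. If $\ov\Omega_1\subset C^t$ and $|\partial\Omega_2|=0$, then $\ov\Omega_2\subset C^t$.
\end{lemma}

\begin{proof}
We omit the superscript $t$ and put $m=1/(1+t)<1$.
Suppose that there is a point $x_0\in\ov\Omega_2\setminus C$.
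Then $u_1(x_0)=u_2(x_0)=0$, and so $v(x_0)=0$.

The orbit $\gamma_2(x_0)$ misses $C$, hence it misses the compact set $\ov\Omega_1$.
Orbits that start near $x_0\neq p_2$ leave any given ball within a bounded time.
So there is $r>0$ such that $\gamma_2(x)$ misses $\ov\Omega_1$ for every $x\in B=B_{2r}(x_0)$.
In particular $B$ misses $\ov\Omega_1$, and $\gen v=\ind{\Omega_2}$ in $B$.
If $x\in B\setminus\ov\Omega_2$, then $\gamma_2(x)$ misses $\ov\Omega_2$ as well.
Such an $x$ lies in the unbounded component of the complement of $\ov\Omega_1\cup\ov\Omega_2$, where $v=0$ by analyticity.
Since $|\partial\Omega_2|=0$, we conclude that
\begin{equation}\label{eq:one}
\gen v=1\quad\text{a.e.\ in }B\cap\{v>0\}.
\end{equation}

There are points $x_1$ arbitrarily close to $x_0$ with $v(x_1)>0$.
Otherwise, in a small ball around $x_0$ we would have $-v\geq0$, $\gen(-v)\leq0$ and $v(x_0)=0$.
The strong maximum principle would give $v\equiv0$ in that ball.
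This is impossible, because the ball meets the open set $\Omega_2$, where $\gen v=1$.

Put $c=(1-m)/(2N)$, and choose such a point with
\[
|x_1-x_0|<r\qquad\text{and}\qquad\|\nabla u_1\|_\infty\,|x_1-x_0|<c\,r^2 .
\]
On the closure of $O=B_r(x_1)\cap\{v>0\}\subset B$ consider
\[
z(x)=v(x)-u_1(x+x_0-x_1)-c\,|x-x_1|^2 .
\]
We have $\gen u_1\leq\sigma_1\leq m$ a.e.\ in $\R^N$, and $\gen|x-x_1|^2\leq2N$.
By \eqref{eq:one},
\[
\gen z\geq1-m-2Nc=0\quad\text{in }O .
\]
At the points of $\partial O$ where $v=0$ we have $z\leq0$.
At the other points of $\partial O$ we have $|x-x_1|=r$, and $v=u_1-u_2\leq u_1$ gives
\[
z(x)\leq u_1(x)-u_1(x+x_0-x_1)-c\,r^2<0 .
\]
The weak maximum principle yields $z\leq0$ in $O$.
But $x_1\in O$ and $z(x_1)=v(x_1)-u_1(x_0)=v(x_1)>0$, a contradiction.
\end{proof}

\subsection{Proof of Theorems \ref{theorem:main} and \ref{teo:general}}

\begin{proof}
Let $t\in M$ with $t>0$, and let $C^t$ be the common region of Lemma \ref{lem:common}.
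As $\Omega_1$ is blunt, Lemma \ref{lem:enlargement}(a) and (c) give $\ov\Omega_1\subset C^t$.
By Lemma \ref{lem:cover}, also $\ov\Omega_2\subset C^t$.
Hence the complement of $\ov\Omega_1\cup\ov\Omega_2$ is an open set that contains $\R^N\setminus C^t$,
and on it $\ind{\Omega_1}=\ind{\Omega_2}=0$.
Lemma \ref{lem:persistence} now gives $|\Omega_1\,\triangle\,\Omega_2|=0$.
\end{proof}

\end{document}
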